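\documentclass{amsbook}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[chapter]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{chapter}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ptens}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Counterexamples to the Synthesis Problems of Eymard and Herz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nonabelian duality depends on approximating operators by operators whose
Fourier transforms have compact support. Two long-standing problems ask
how well this can be done for convolution operators on a group. We show
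that both have negative answers.

We construct a finitely presented group $G$ and a function on $G$ which
acts boundedly by convolution on $\ell^p(G)$ for $1<p<\infty$. On
$\ell^2(G)$ the operator belongs to $C_r^*(G)$, but not to the weak$^*$
closed span of the translations occurring in its Fourier series. Thus the
Fourier algebra fails Eymard's condition $u\in\overline{uA(G)}$. For every
$p\ne2$ the operator does not belong to the weak$^*$ closed span of all
translations. Thus $CV_p(G)\ne PM_p(G)$, which answers Herz's question.

As applications, we show that crossed products do not distinguish the
invariant subspaces of $C_r^*(G)$, and that $C_r^*(G)$ fails
Grothendieck's approximation property.
\end{abstract}

\maketitle

\chapter*{Introduction}

When a compact abelian group acts on a $C^*$-algebra, every element has a
Fourier series, and Fej\'er's theorem rebuilds the element from the terms
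of that series. In \emph{nonabelian duality} the action is replaced by a
coaction $\delta$ of a locally compact group $G$, and the summability
kernels are replaced by slice maps $\delta_v$, where $v$ runs through
Eymard's Fourier algebra $A(G)$. The memoir \cite{EKQR} of Echterhoff,
Kaliszewski, Quigg and Raeburn shows how much rests on these maps. The
coactions in its categories are nondegenerate, so that the elements
$\delta_v(a)$ span a dense subspace, and Mansfield's imprimitivity
bimodule is assembled from those for which $v$ has compact support
\cite[Sections A.4 and B.2]{EKQR}.

Nondegeneracy lets us use the whole algebra to approximate a given
element. \emph{Synthesis} is the demand that an element be recovered from
its own Fourier series. For the most basic example in the subject, the
convolution operators on $G$ itself, this demand leads to two classical
problems. We state them for discrete groups.

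\emph{Eymard's problem} \cite{Eym} dates from 1964. Does every operator in
the group von Neumann algebra $VN(G)$ lie in the weak$^*$ closed span of
the translations which occur in its Fourier series? Equivalently, does
every $u\in A(G)$ lie in the closure of $uA(G)$? This property is also
called Ditkin's condition at infinity, and it is a hypothesis in many
results on spectral synthesis; see \cite{KL}.

\emph{Herz's problem} \cite{Herz} dates from the early 1970s. The
commutation theorem says that an operator on $\ell^2(G)$ which commutes
with right translations lies in the weak$^*$ closed span of the left
translations. Is the same true on $\ell^p(G)$? In the usual notation, is
$CV_p(G)=PM_p(G)$? See \cite{Der} for the background.

Both answers are positive for amenable groups, and more generally for
groups with the approximation property (AP) of Haagerup and Kraus
\cite{HK}; for Herz's problem this is due to Cowling \cite{Cow} and to
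Daws and Spronk \cite{DS}. Lafforgue and de la Salle \cite{LS} showed that
$SL_3(\mathbb Z)$ does not have the AP, and Vergara \cite{Ver} showed that
it does not have the $L^p$ version either. It is also known that Fej\'er's
theorem for crossed products with \emph{arbitrary coefficients}
characterizes the AP \cite{CN}; related results for operator spaces are in
\cite{And,CDK}. These negative results do not decide the problems of
Eymard and Herz, which concern scalar coefficients. We know of no earlier
counterexample to either problem, among discrete or locally compact
groups.

Our purpose is to give one. We shall construct a single function $y$, on a
single group, which is a counterexample to Eymard's problem when it acts
on $\ell^2$, and to Herz's problem when it acts on $\ell^p$ for any
$p\ne2$ (Theorems~\ref{thm-eymard} and~\ref{thm-herz}).

To explain the construction, we start from a double series which has two
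different sums. Suppose we have \emph{points} $e$, finite sets of points
$i$ called \emph{blocks}, and numbers $a_e$ and $w_i$ such that
\[
\sum_i|w_i|<\infty,\qquad
\sum_{e\in i}a_e=0\ \text{ for all $i$},\qquad
\sum_{i\ni e}w_i=0\ \text{ for all but finitely many $e$}.
\]
The numbers $a_ew_i$, for $e\in i$, have sum $0$ when they are grouped by
blocks, but they can have sum $1$ when they are grouped by points. We
realize the points as finite subgroups $L_e$ of a group $\Gamma$, and the
blocks as larger finite subgroups $H_i$. If $\mu_e$ is the uniform
probability measure on $L_e$, then pairing $\sum a_e\mu_e$ with the
function $\sum w_i1_{H_i}\in A(\Gamma)$ sums the series by blocks.
Multiplying the two functions pointwise sums it by points. The discrepancy
answers Eymard's question, provided that $\sum a_e\mu_e$ is a bounded
convolution operator. The main work is to arrange this boundedness.

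For Herz's problem the function $\sum w_i1_{H_i}$ has to be replaced by
one which vanishes identically. So we must discard the part of each $H_i$
which lies outside the subgroups $L_e$, at a cost which stays bounded.
This cannot be done on Hilbert space. It can be done for $p\ne2$, because
then the numerical range of an averaging projection contains a disc about
the origin.

\section*{Outline}

Chapter~\ref{chap-conv} fixes the notation and contains the one estimate
which needs $p\ne2$: spheres of fixed radius in a product of finite groups
have bounded norm in $A_p$. The proof uses Riesz products.

In Chapter~\ref{chap-blocks} we build the groups $H_i$. Each contains two
families of subgroups, of different orders, whose averages are nearly
equal as convolution operators. The comparison is a form of agreement
testing in the style of Raz and Safra \cite{RS}, and the argument follows
one used by Bhangale, Dinur and Livni Navon \cite{BDL} to compare tests
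with different intersection dimensions.

In Chapter~\ref{chap-groups} we glue blocks along a graph of large girth,
in the spirit of \cite{Gro}, using nonpositively curved complexes of
groups \cite{BH}. The key result, Proposition~\ref{prop-norm}, says that
the norm of $\sum a_e\mu_e$ is controlled by the norms of its restrictions
to single blocks. Its proof is a geometric version of the splitting of a
free product according to last letters, as in \cite{Haa}.

The main theorems are stated and proved in Chapter~\ref{chap-main}. The
idea of moving an average to infinity through steps of summable cost comes
from Lafforgue's work on strong property (T) \cite{Laf,LS}, and has an
ancestor in \cite{Enf,Dav}. Chapter~\ref{chap-apps} gives the
applications, and an appendix contains the graph-theoretic lemma we need.

\section*{Epilogue}

Our group is made for the purpose, and we have not tried to economize on
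the constants. The method does not decide either problem for
$SL_3(\mathbb Z)$ or $SL_3(\mathbb R)$. Nor does it bear on the question,
recorded in \cite[Section A.3]{EKQR}, of whether coactions on
$C^*$-algebras are automatically nondegenerate: the coaction considered
here is nondegenerate, and the degeneracy we find occurs in its invariant
subspaces.

\chapter{Convolution Operators and Coefficient Functions}
\label{chap-conv}

This chapter sets up the duality between convolution operators and
coefficient functions, and estimates the functions we shall need.

\section{Notation}

All groups are discrete and all scalars are complex. Throughout,
$1<p<\infty$, $p'$ is the conjugate exponent, and $r=\max(p,p')$. We write
$1_X$ both for the indicator of a set $X$ and for the corresponding
multiplication operator.

For a function $x$ on a group $G$, let $\lambda_p(x)$ be left convolution
by $x$ on $\ell^p(G)$, and let $\lambda_p(s)$ be left translation by
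$s\in G$. The space $B(\ell^p(G))$ is the dual of the projective tensor
product $\ell^p(G)\ptens\ell^{p'}(G)$, with
$\langle T,\xi\otimes\eta\rangle=\sum_s(T\xi)(s)\eta(s)$.

\begin{defn}
The algebra $CV_p(G)$ consists of the bounded operators on $\ell^p(G)$
which commute with right translations; these are the bounded operators of
the form $\lambda_p(x)$. The algebra $PM_p(G)$ is the weak$^*$ closed span
of $\lambda_p(G)$. The \emph{coefficient function} of
$t\in\ell^p(G)\ptens\ell^{p'}(G)$ is
\[
\hat t(s)=\langle\lambda_p(s),t\rangle,
\]
and $A_p(G)$ is the space of coefficient functions, with the quotient
norm.
\end{defn}

Thus every $T\in PM_p(G)$ annihilates every $t$ with $\hat t=0$. For $p=2$
we have $CV_2(G)=PM_2(G)=VN(G)$, and its predual is $A(G)=A_2(G)$. The
finitely supported functions are dense in $A(G)$.

If $t$ is a finite sum of tensors of finitely supported functions, we say
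that $t$ is \emph{finite}. In that case
\begin{equation}\label{eq-finite}
\langle\lambda_p(x),t\rangle=\sum_sx(s)\hat t(s)
\qquad\text{whenever $\lambda_p(x)$ is bounded.}
\end{equation}
Every finitely supported function is the coefficient function of a finite
tensor. A tensor over a subgroup $H$ of $G$ is also a tensor over $G$, and
its coefficient function then vanishes off $H$. For finite $H$, the tensor
$|H|^{-1}1_H\otimes1_H$ shows that $1_H$ has norm at most $1$ in $A_p(G)$.

\begin{lem}\label{lem-basic}
Let $K$ and $K'$ be finite groups, $u\in A_p(K)$ and $u'\in A_p(K')$. Then
$\|u\otimes u'\|_{A_p(K\times K')}\le\|u\|\,\|u'\|$, and
$\|u|_H\|_{A_p(H)}\le\|u\|$ for every subgroup $H$ of $K$.
\end{lem}

\begin{proof}
The first inequality holds because $\ell^p$ norms are multiplicative on
elementary tensors. For the second, split $\xi$ and $\eta$ over the right
cosets $c$ of $H$. For $h\in H$ we have
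$\langle\lambda_p(h),\xi\otimes\eta\rangle
=\sum_c\langle\lambda_p(h),\xi1_c\otimes\eta1_c\rangle$, and
$\sum_c\|\xi1_c\|_p\|\eta1_c\|_{p'}\le\|\xi\|_p\|\eta\|_{p'}$ by
H\"older's inequality.
\end{proof}

\section{Spheres in product groups}

For $s$ in a direct product, let $|s|$ be the number of nontrivial
coordinates of $s$.

\begin{prop}\label{prop-sphere}
For each $p\ne2$ there is a constant $C_p$ such that, for every finite
product $K=K_1\times\dots\times K_k$ of finite groups and for
$j\in\{1,2\}$, the indicator of $\{s\in K:|s|=j\}$ has norm at most $C_p$
in $A_p(K)$.
\end{prop}

\begin{proof}
Let $X$ be a random variable which equals $2$ with probability $1/3$ and
$-1$ with probability $2/3$. For $z\in\mathbb C$ with $|z|<1$, put
\[
X_z=X+z,\qquad
Y_z=\frac{\overline{X_z}\,|X_z|^{p-2}}{\E|X_z|^p},\qquad
\epsilon(z)=\E X_z\,\E Y_z=z\,\E Y_z.
\]
Then $\E(X_zY_z)=1=\|X_z\|_p\|Y_z\|_{p'}$. The function $z\mapsto\E Y_z$
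is smooth, and
\[
\E Y_0=\frac{2^{p-1}-2}{2^p+2}\ne0
\]
because $p\ne2$. By the inverse function theorem, the range of $\epsilon$
contains a disc $\{|\epsilon|\le c\}$ with $0<c\le1$.

Fix $z$ and a finite group $A$. Let $(\xi(h),\eta(h))$, for $h\in A$, be
independent copies of $(X_z,Y_z)$, and put
$t=|A|^{-1}\E(\xi\otimes\eta)$. H\"older's inequality gives
\[
\|t\|\le|A|^{-1}\bigl(\E\|\xi\|_p^p\bigr)^{1/p}
\bigl(\E\|\eta\|_{p'}^{p'}\bigr)^{1/p'}=1.
\]
We have $\hat t(1)=1$ and, by independence, $\hat t(s)=\epsilon(z)$ for
$s\ne1$. So Lemma~\ref{lem-basic} shows that $s\mapsto\epsilon^{|s|}$ has
norm at most $1$ in $A_p(K)$ whenever $|\epsilon|\le c$. The indicator in
question is
\[
s\mapsto\frac{c^{-j}}{2\pi}\int_0^{2\pi}
e^{-ij\theta}(ce^{i\theta})^{|s|}\,d\theta,
\]
and we can take $C_p=c^{-2}$.
\end{proof}

\begin{rem}
For $p=2$ the numbers $\epsilon(z)$ all lie in $[0,1]$. This is the only
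point in the paper at which the hypothesis $p\ne2$ enters.
\end{rem}

\chapter{The Blocks}
\label{chap-blocks}

We now construct the finite groups from which our example is assembled.
For a finite group $L$, let $\mu_L$ be the uniform probability measure on
$L$. If $L$ is a subgroup of a finite abelian group $H$, then the Fourier
transform of $\mu_L$ is the indicator of the set of characters of $H$
which are trivial on $L$.

\section{Two kinds of block}

\begin{defn}
A \emph{block} is a finite abelian group $H$ together with a nonempty
family of nontrivial subgroups, called its \emph{places}, any two of which
intersect trivially. We write $X(H)$ for the union of the places.
\end{defn}

\begin{ex}
A \emph{product block} is a finite direct product of nontrivial finite
abelian groups, with the factors as places.
\end{ex}

\begin{ex}\label{ex-grass}
Let $\F$ be a field with $f\ge4$ elements, let $V$ be a nonzero finite
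vector space over $\F$, and let $J$ be the set of $3$-dimensional
subspaces of $\F^5$. Put
\[
H=\Bigl\{z\in\bigoplus_{U\in J}V\otimes_\F U:
\sum_Uz_U=0\text{ in }V\otimes_\F\F^5\Bigr\}.
\]
For distinct $U,U'\in J$, the elements of $H$ supported in $\{U,U'\}$ form
a subgroup $L_{UU'}\cong V\otimes(U\cap U')$. Every nonzero element of
this subgroup has support exactly $\{U,U'\}$. So $H$ is a block with
places $L_{UU'}$, and we call it a \emph{Grassmann block}.

We call the pair $\{U,U'\}$, and its place, \emph{small} if
$\dim(U\cap U')=1$, and \emph{large} if $\dim(U\cap U')=2$. Every pair is
of one of these kinds. Small places are isomorphic to $V$, and large ones
to $V\oplus V$. We have $f^6\le|J|\le2f^6$, and the numbers of small and
large pairs are
\[
S(f)=\tfrac12|J|\,f^4(f^2+f+1),\qquad
D(f)=\tfrac12|J|\,f(f+1)(f^2+f+1).
\]
In particular,
\begin{equation}\label{eq-counts}
f^{10}\le2D(f)<S(f),\qquad S(f)+D(f)\le2f^{12}.
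\end{equation}
\end{ex}

\begin{lem}\label{lem-places}
If $H$ is a product block or a Grassmann block and $p\ne2$, then the
indicator of $X(H)\setminus\{1\}$ has norm at most $C_p$ in $A_p(H)$.
\end{lem}

\begin{proof}
In a product block this set is $\{|s|=1\}$. In a Grassmann block it is the
intersection of $H$ with the subset $\{|z|=2\}$ of
$\bigoplus_UV\otimes U$. Apply Proposition~\ref{prop-sphere} and
Lemma~\ref{lem-basic}.
\end{proof}

\section{Comparing small and large places}

Let $H$ be a Grassmann block. Every character of $H$ is the restriction of
a family $\chi=(\chi_U)_{U\in J}$, where $\chi_U$ is a character of
$V\otimes U$. It is trivial on $L_{UU'}$ exactly when $\chi_U$ and
$\chi_{U'}$ coincide on $V\otimes(U\cap U')$, and we then say that the
pair \emph{agrees}. Let $\alpha_1(\chi)$ and $\alpha_2(\chi)$ be the
proportions of small and of large pairs which agree.

\begin{lem}\label{lem-agree}
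For every $\chi$ we have $|\alpha_1(\chi)-\alpha_2(\chi)|\le3/f$.
\end{lem}

\begin{proof}
For a $1$-dimensional subspace $\ell$ of $\F^5$, let
$J_\ell=\{U\in J:\ell\subseteq U\}$. We identify $J_\ell$ with the set of
lines in the projective $3$-space $\mathbb P(\F^5/\ell)$. Large pairs in
$J_\ell$ correspond to pairs of lines which meet, and small pairs to skew
pairs. These define two complementary regular graphs on $J_\ell$, of
degrees $f(f+1)^2$ and $f^4$.

Let $M$ be the adjacency matrix of the first graph, and let $N$ be the
point-line incidence matrix. Then $N^{\mathsf T}N=(f+1)I+M$, while
$NN^{\mathsf T}$ is the sum of $(f^2+f)I$ and the all-ones matrix. So on
the orthogonal complement of the constants, the eigenvalues of $M$ lie in
$[-(f+1),f^2-1]$, and those of the second graph lie in $[-f^2,f]$.
Consequently the normalized adjacency matrices of the two graphs are
within $1/f$ in norm of the projection onto the constants.

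Partition $J_\ell$ according to the restriction of $\chi_U$ to
$V\otimes\ell$. Apply the last estimate to the indicators of the classes
$c$, and sum over $c$. We find that in either graph the proportion of
edges lying inside a class is within $1/f$ of $\sum_c(|c|/|J_\ell|)^2$.
The two proportions therefore differ by at most $2/f$.

Now average over $\ell$. The proportion for the second graph averages to
$\alpha_1(\chi)$. The proportion for the first graph averages to the
probability $\alpha$ that, for a random large pair $\{U,U'\}$ and a random
$\ell\subseteq U\cap U'$, the characters $\chi_U$ and $\chi_{U'}$ coincide
on $V\otimes\ell$. Any two of the $f+1$ subgroups $V\otimes\ell$ generate
$V\otimes(U\cap U')$. So if the pair does not agree, the characters
coincide on at most one of them. Hence
$\alpha_2(\chi)\le\alpha\le\alpha_2(\chi)+1/(f+1)$, and the result
follows.
\end{proof}

We shall need to use fewer small places than large ones, so we thin out
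the small places.

\begin{prop}\label{prop-block}
There is a constant $f_*$ with the following property. Let $H$ be a
Grassmann block with $f\ge f_*$, and let $d$ be an integer with
$f^9\le d\le S(f)$. Then there is a set $\mathcal D$ of $d$ small places
such that
\[
\kappa=\frac1d\sum_{L\in\mathcal D}\mu_L
-\frac1{D(f)}\sum_{L\text{ large}}\mu_L
\]
satisfies $\|\lambda_2(\kappa)\|\le f^{-1/3}$. Moreover,
$\|\lambda_p(\kappa)\|\le2f^{-2/(3r)}$ for all $p$.
\end{prop}

\begin{proof}
The set of small pairs which agree for $\chi$ is determined by the
partitions of the sets $J_\ell$ used in the preceding proof. There are at
most $2f^4$ subspaces $\ell$, and $|J_\ell|\le2f^4$. So at most
$(2f^4)^{4f^8}$ sets of small pairs arise in this way, whatever the size
of $V$.

Choose $\mathcal D$ uniformly at random among the sets of $d$ small
places. By Hoeffding's inequality for sampling without replacement
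\cite[Section 6]{Hoe}, the density of a fixed set within $\mathcal D$
differs from its density among all small pairs by more than
$\frac12f^{-1/3}$ with probability at most
\[
2\exp(-\tfrac12df^{-2/3})\le2\exp(-\tfrac12f^{25/3}).
\]
If $f$ is large, some $\mathcal D$ therefore avoids all these events. By
Lemma~\ref{lem-agree}, the Fourier transform of $\kappa$ is then bounded
by $\frac12f^{-1/3}+3/f\le f^{-1/3}$. The last assertion follows from the
Riesz--Thorin theorem, since $\kappa$ has $\ell^1$ norm at most $2$.
\end{proof}

\chapter{The Groups}
\label{chap-groups}

In this chapter we glue blocks along their places, and estimate
convolution operators on the resulting group.

\section{Configurations}

\begin{defn}
A \emph{configuration} consists of the following data:
\begin{enumerate}
\item a countable, locally finite bipartite graph $\Theta$ with vertex set
$E\sqcup I$, which has no isolated vertices and has girth at least $12$;
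\item a finite abelian group $L_e$ for each $e\in E$;
\item a block $H_i$ for each $i\in I$, with places indexed by the
neighbours of $i$;
\item for each edge $\{e,i\}$, an isomorphism of $L_e$ onto the
corresponding place of $H_i$.
\end{enumerate}
We call the elements of $E$ \emph{points}, write $e\in i$ when $\{e,i\}$
is an edge, and write $\mu_e$ for $\mu_{L_e}$. The \emph{group of the
configuration} is the group $\Gamma$ obtained from the free product of the
$H_i$ by identifying, for each $e$, all the copies of $L_e$.
\end{defn}

\begin{prop}\label{prop-cat}
The groups $H_i$ embed in $\Gamma$. Let $\X$ be the simplicial complex
with vertex set
\[
\Gamma\ \sqcup\ \bigsqcup_{e\in E}\Gamma/L_e\ \sqcup\
\bigsqcup_{i\in I}\Gamma/H_i
\]
and with triangles $(g,gL_e,gH_i)$ for $g\in\Gamma$ and $e\in i$. Give
each triangle the metric of a fixed Euclidean triangle whose angles at
these vertices are $\pi/6$, $\pi/2$ and $\pi/3$. Then $\X$ is a
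\textup{CAT(0)} space.
\end{prop}

\begin{proof}
The inclusions $\{1\}\to L_e\to H_i$ define a simple complex of groups
over the cone on $\Theta$, and its direct limit is $\Gamma$. We use the
developability theorem \cite[Theorem II.12.28]{BH}. It says that, for a
simple complex of groups over a simply connected Euclidean complex with
finitely many shapes, if the local developments are nonpositively curved,
then the local groups embed in the direct limit and the development is
CAT(0). In dimension two, the curvature condition says that no link
contains a cycle shorter than $2\pi$ \cite[Chapter II.5]{BH}.

At the cone point the link is $\Theta$, with edges of length $\pi/6$. At
$e$ it is the complete bipartite graph on $L_e$ and $\{i:e\in i\}$, with
edges of length $\pi/2$. At $i$ it is the incidence graph between the
elements of $H_i$ and the cosets of its places, with edges of length
$\pi/3$. This last graph has girth at least $6$, because two distinct
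cosets have at most one element in common. So the condition holds at every
vertex.
\end{proof}

The links in $\X$ are the graphs just described. We call the vertices
$gL_e$ \emph{point cosets} of type $e$, and the vertices $gH_i$
\emph{block cosets} of type $i$. We write $v\subset b$ when the point
coset $v$ is adjacent to the block coset $b$.

We shall use four standard facts about $\X$
\cite[Chapters I.7, II.1 and II.2]{BH}. The angle between two directions
at a vertex is the minimum of $\pi$ and their distance in the link. Two
geodesics which meet at an angle $\pi$ form a geodesic, and geodesics are
unique. If one angle of a geodesic triangle is at least $\pi/2$, then the
others are less than $\pi/2$. Finally, the fixed set of an isometry is
convex.

\begin{lem}\label{lem-intersect}
In $\Gamma$ we have $L_e\cap L_{e'}=\{1\}$ if $e\ne e'$, and
$L_e\cap H_i=\{1\}$ if $e\notin i$.
\end{lem}

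\begin{proof}
Let $1\ne s\in L_e$. The action of $s$ on $\X$ preserves types and moves
every vertex in $\Gamma$. So its fixed set is a connected graph whose
vertices are point cosets and block cosets. Suppose that two fixed point
cosets $gL_{e_1}$ and $ghL_{e_2}$, with $h\in H_i$, are adjacent to
$gH_i$. Since $H_i$ is abelian, $g^{-1}sg$ lies in both of the places
$L_{e_1}$ and $L_{e_2}$, and so $e_1=e_2$. By connectedness, every fixed
point coset has type $e$. This proves the first assertion. If $s\in H_i$,
then the fixed vertex $H_i$ has a fixed neighbour, which must have type
$e$; thus $e\in i$.
\end{proof}

\section{Separating the cosets}

For the rest of this chapter we suppose that we are given numbers
$\Delta_e$ such that
\begin{equation}\label{eq-Delta}
\Delta_e\ge1+\deg e,\qquad
\Delta_e\ge\deg i\ \text{ whenever }e\in i,\qquad
|L_e|>2\Delta_e.
\end{equation}

Let $o$ be the vertex $1\in\Gamma$ of $\X$. For any other vertex $c$, let
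$\nu(c)$ be the point of the link of $c$ given by the geodesic from $c$ to
$o$. If $c$ is a coset, choose a closed edge of its link which contains
$\nu(c)$. Exactly one endpoint of this edge is an element of $c$, and we
denote that endpoint by $\gamma(c)$.

\begin{defn}
For a block coset $b$ of type $i$, put
\[
\Omega_b=b\setminus\gamma(b)X(H_i).
\]
Thus $\Omega_b$ is obtained from $b$ by removing the point cosets
$v\subset b$ which contain $\gamma(b)$. We say that $b$ \emph{owns} a
point coset $v\subset b$ if $\gamma(b)\notin v$. A point coset with no
owner is called \emph{free}.
\end{defn}

\begin{lem}\label{lem-owner}
The sets $\Omega_b$ are pairwise disjoint. Let $v\subset b$ have type $e$.
If $b$ owns $v$, then $|v\setminus\Omega_b|\le\Delta_e$, and otherwise
$v\cap\Omega_b=\emptyset$. No point coset has two owners.
\end{lem}

\begin{proof}
Let $g\in\Omega_b$. The chosen edge in the link of $b$ joins $\gamma(b)$
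to a point coset $v_0$ which contains $\gamma(b)$. By the definition of
$\Omega_b$, the vertex $g$ of this link is at least four edges from
$\gamma(b)$ and at least three edges from $v_0$. Its distance from
$\nu(b)$ is therefore at least $\pi$. So the edge from $g$ to $b$,
followed by the geodesic from $b$ to $o$, is the geodesic from $g$ to $o$.
Hence $g$ determines $b$.

If $b$ owns $v$, then each point coset $v'\subset b$ through $\gamma(b)$
meets $v$ in at most one element, and there are at most $\Delta_e$ such
$v'$. If $b$ does not own $v$, then $v$ was removed in forming $\Omega_b$.
Finally, two owners of $v$ would give two disjoint subsets of $v$, each
containing more than half of its elements.
\end{proof}

For each point coset $v$ we now put
\[
v^\circ=
\begin{cases}
v\cap\Omega_b&\text{if $b$ owns $v$,}\\
v\setminus\bigl(\{\gamma(v)\}\cup\{\gamma(b):v\subset b\}\bigr)
&\text{if $v$ is free.}
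\end{cases}
\]
In both cases $|v\setminus v^\circ|\le\Delta_e$, where $e$ is the type of
$v$.

\begin{lem}\label{lem-free}
The sets $v^\circ$, for $v$ free, are pairwise disjoint.
\end{lem}

\begin{proof}
Suppose that $v\ne v'$ are free and that $g\in v^\circ\cap v'^\circ$.
Since $g\ne\gamma(v)$, the vertex $g$ is not an endpoint of the chosen
edge in the link of $v$. So the angle at $v$ between $g$ and $o$ is at
least $\pi/2$. It follows that $g\ne o$, and that the angle at $g$ between
$v$ and $o$ is less than $\pi/2$. The same holds for $v'$. Thus $v$ and
$v'$ are at distance less than $\pi$ in the link of $g$, and so are either
two or four edges apart.

In the first case there is a block coset $b$ adjacent to both $v$ and
$v'$. Since both are free, $\gamma(b)\in v\cap v'=\{g\}$. This contradicts
$g\in v^\circ$.

In the second case there is a path $v,b,v_1,b',v'$ in the link of $g$,
with $b\ne b'$. Since $v$ is free and $g\in v^\circ$, we have
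$\gamma(b)\in v\setminus\{g\}$. But $v\cap v_1=\{g\}$, so $b$ owns $v_1$.
By symmetry $b'$ also owns $v_1$, which contradicts
Lemma~\ref{lem-owner}.
\end{proof}

\section{The norm estimate}

The functions $z_i$ in the next result will be needed only to show that
our operator lies in $C_r^*(\Gamma)$.

\begin{prop}\label{prop-norm}
Let $(a_e)_{e\in E}$ be scalars, and let $z_i$ be functions on the $H_i$,
all but finitely many of which are zero. Suppose that the numbers
\begin{align*}
R_1&=\sup_i\Bigl\|\lambda_p\Bigl(z_i+\sum_{e\in i}a_e\mu_e\Bigr)\Bigr\|,
&R_2&=\sup_e|a_e|,\\
R_3&=2\sum_e|a_e|\Bigl(\frac{\Delta_e}{|L_e|}\Bigr)^{1/r},
&R_4&=\sum_i\bigl(\|1_{X(H_i)}\lambda_p(z_i)\|
+\|\lambda_p(z_i)1_{X(H_i)}\|\bigr)
\end{align*}
are finite, where the norms are taken on $\ell^p(H_i)$. Then
$x=\sum_ea_e\mu_e+\sum_iz_i$ defines a bounded convolution operator on
$\ell^p(\Gamma)$, and
\[
\|\lambda_p(x)\|\le R_1+R_2+R_3+R_4.
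\]
\end{prop}

\begin{proof}
The series for $x$ converges absolutely at each element of $\Gamma$, since
$R_3<\infty$. Inversion in $\Gamma$ conjugates $\lambda_p(x)$ to the
operator $T$ given by $(T\xi)(g)=\sum_hx(h)\xi(gh)$, so it is enough to
estimate $T$.

For a point coset $v$ of type $e$, put $a_v=a_e$, and let
$P_v\xi=|v|^{-1}\bigl(\sum_{g\in v}\xi(g)\bigr)1_v$. For a block coset $b$
of type $i$, let $Z_b$ be the operator on $\ell^p(b)$ defined by $z_i$ in
the way that $T$ is defined by $x$. Entry by entry, the matrix of $T$ is
$\sum_va_vP_v+\sum_bZ_b$. Put $P_v^\circ=1_{v^\circ}P_v1_{v^\circ}$. By
Lemma~\ref{lem-owner},
\begin{align*}
T&=\sum_b1_{\Omega_b}\Bigl(Z_b+\sum_{v\subset b}a_vP_v\Bigr)1_{\Omega_b}
+\sum_{v\text{ free}}a_vP_v^\circ\\
&\qquad+\sum_va_v(P_v-P_v^\circ)
+\sum_b(Z_b-1_{\Omega_b}Z_b1_{\Omega_b}).
\end{align*}
The first sum is block diagonal by Lemma~\ref{lem-owner}, so its norm is
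at most $R_1$. The second is block diagonal by Lemma~\ref{lem-free}, so
its norm is at most $R_2$.

For $v$ of type $e$ we have
\[
\|P_v-P_v^\circ\|
\le\|1_{v\setminus v^\circ}P_v\|+\|P_v1_{v\setminus v^\circ}\|
\le2(\Delta_e/|L_e|)^{1/r}.
\]
The cosets of one type are disjoint, so the same bound holds for the sum
of these operators over all $v$ of type $e$. Summing over $e$ shows that
the third sum has norm at most $R_3$. The fourth is treated in the same
way, one type $i$ at a time. Since $b\setminus\Omega_b$ is a left
translate of the symmetric set $X(H_i)$, its norm is at most $R_4$.
\end{proof}

\chapter{The Counterexamples}
\label{chap-main}

\section{Statement of the main results}

Both of our main theorems will be read off from the following one.

\begin{thm}\label{thm-main}
There are a countable, recursively presented group $\Gamma$ and a function
$y\colon\Gamma\to\mathbb R$ with the following properties.
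\begin{enumerate}
\item The operator $\lambda_p(y)$ is bounded for $1<p<\infty$, and
$\lambda_2(y)\in C_r^*(\Gamma)$.
\item There exists $u\in A(\Gamma)$ such that $u(s)y(s)=0$ for all
$s\in\Gamma$, but $\langle\lambda_2(y),u\rangle=-1$.
\item For each $p\ne2$ there exists
$t\in\ell^p(\Gamma)\ptens\ell^{p'}(\Gamma)$ such that $\hat t=0$, but
$\langle\lambda_p(y),t\rangle=-1$.
\end{enumerate}
\end{thm}

A countable, recursively presented group embeds in a finitely presented
group, by the theorems of Higman--Neumann--Neumann and Higman
\cite[Sections IV.3 and IV.7]{LSch}. So the next two theorems apply, in
particular, to some finitely presented group $G$.

\begin{thm}\label{thm-eymard}
Let $G$ be a discrete group which contains $\Gamma$. There is an element
of $C_r^*(G)$ which does not lie in the weak$^*$ closed span of the
translations occurring in its Fourier series. There is also a function
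$u\in A(G)$ such that $u\notin\overline{uA(G)}$.
\end{thm}

\begin{thm}\label{thm-herz}
Let $G$ be a discrete group which contains $\Gamma$. Then
$CV_p(G)\ne PM_p(G)$ for every $p\in(1,\infty)$ with $p\ne2$.
\end{thm}

\section{The configuration}

Write a positive integer $n$ as $100k+l$ with $0\le l<100$, and put
\[
j_n=(100+l)2^k,\qquad f_n=2^{j_n},\qquad
V_n=(\mathbb Z/2)^{199!\,\cdot\,2^n}.
\]
The rank of $V_n$ is divisible by $j_n$, so $V_n$ is a vector space over
the field with $f_n$ elements. Also $V_{n+1}\cong V_n\oplus V_n$ and
$f_n<f_{n+1}\le f_n^{1.01}$. Since $j_n$ is comparable with $2^{n/100}$,
we have
\begin{equation}\label{eq-growth}
\sum_n2^nf_n^{-c}<\infty
\quad\text{and}\quad
\sum_nf_n^C|V_n|^{-c}<\infty
\qquad\text{for all }c,C>0.
\end{equation}
For $n\ge2$, put
\[
D_n=D(f_n),\qquad d_n=2D(f_{n-1}),\qquad
N_n=f_n^{200},\qquad m_n=2N_n/N_{n-1}.
\]
Then $m_n$ is an integer and $m_n\le2f_n^2$. By \eqref{eq-counts},
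\[
f_n^9\le f_{n-1}^{10}\le d_n<S(f_n).
\]
Fix $n_0\ge2$ such that $f_n\ge f_*$ and $|V_n|>4f_n^{12}$ for all
$n\ge n_0$.

For each $n\ge n_0$, take $N_n$ copies of the Grassmann block defined by
$f_n$ and $V_n$, and call them the \emph{main blocks of level $n$}. In
each of them, choose $d_n$ small places as in
Proposition~\ref{prop-block}, and call these the \emph{lower} places. Call
the $D_n$ large places \emph{upper}, and the remaining $S(f_n)-d_n$ small
places \emph{spare}. We write $\kappa_i$ for the function which
Proposition~\ref{prop-block} associates to the main block $i$. Take also
$N_n$ product blocks, each with $S(f_n)-d_n$ places isomorphic to $V_n$,
and call them the \emph{auxiliary blocks of level $n$}.

We create one point for each of the following places, and join it to that
place.
\begin{itemize}
\item The lower places of level $n_0$ give a set of points $E_{n_0}$.
\item The upper places of level $n$ give a set of points $E_{n+1}$.
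\item The spare places of level $n$ give a set of points $E_n'$.
\end{itemize}
For $e\in E_n\cup E_n'$ we put $L_e=V_n$. The remaining places are filled
as follows.
\begin{itemize}
\item For $n>n_0$, the lower places of level $n$ are filled with points of
$E_n$, each point being used $m_n$ times. This is possible because
$m_n|E_n|=m_nN_{n-1}D_{n-1}=N_nd_n$.
\item The places of the auxiliary blocks of level $n$ are filled with
points of $E_n'$, each point being used once.
\end{itemize}
In every case $L_e$ is isomorphic to the place it fills, and we fix an
isomorphism.

We carry out these steps level by level, and at each level we attach the
main blocks before the auxiliary ones. Newly created points are leaves, so
they produce no cycles. Each filling of level $n$ adds at least
$N_n=f_n^{200}$ edges, and leaves all degrees at most $2f_n^{12}$. Since
$f_n^{200}>4(2f_n^{12})^{11}$, Lemma~\ref{lem-girth} lets us choose each
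filling so that the girth remains at least $12$.

We thus obtain a configuration, and we let $\Gamma$ be its group.
Condition \eqref{eq-Delta} holds with $\Delta_e=2f_n^{12}$ for
$e\in E_n\cup E_n'$. Each choice we have made is among finitely many
possibilities and is subject to a decidable condition. By always making
the first admissible choice, we obtain a recursive presentation of
$\Gamma$.

Finally, we define coefficients and weights by
\[
a_e=
\begin{cases}
(-2)^n/d_n&e\in E_n,\\
0&e\in E_n',
\end{cases}
\qquad
w_i=
\begin{cases}
\phantom{-}(-2)^{-n}/N_n&i\text{ main of level }n,\\
-(-2)^{-n}/N_n&i\text{ auxiliary of level }n.
\end{cases}
\]
Since $d_{n+1}=2D_n$, every main block $i$ of level $n$ satisfies
\begin{equation}\label{eq-block}
\sum_{e\in i}a_e\mu_e=(-2)^n\kappa_i,
\qquad\text{and in particular}\qquad
\sum_{e\in i}a_e=0.
\end{equation}
A point of $E_{n+1}$ lies in one main block of level $n$ and in
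$m_{n+1}=2N_{n+1}/N_n$ main blocks of level $n+1$. A point of $E_n'$ lies
in one main block and one auxiliary block, both of level $n$. Therefore
\begin{equation}\label{eq-weights}
\sum_i|w_i|<\infty,
\qquad\text{and}\qquad
\sum_{i\ni e}w_i=0\quad\text{for all }e\notin E_{n_0}.
\end{equation}

\section{The operator}

By Lemma~\ref{lem-intersect}, the sets $L_e\setminus\{1\}$ are pairwise
disjoint. So we can define
\[
y(s)=
\begin{cases}
a_e/(|L_e|-1)&\text{if $s\in L_e\setminus\{1\}$ and $e\notin E_{n_0}$,}\\
0&\text{otherwise.}
\end{cases}
\]

\begin{prop}\label{prop-bounded}
The operator $\lambda_p(y)$ is bounded for $1<p<\infty$, and
$\lambda_2(y)\in C_r^*(\Gamma)$.
\end{prop}

\begin{proof}
For $n\ge n_0$, put $x_n=\sum_{k>n}\sum_{e\in E_k}a_e\mu_e$. We have
$|E_k|\le2f_k^{212}$, and $|a_e|\le2^kf_k^{-9}$ for $e\in E_k$. The
function $y-x_{n_0}$ has $\ell^1$ norm at most $2\sum_e|a_e|/|L_e|$, which
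is finite by \eqref{eq-growth}. So it suffices to prove both assertions
for $x_{n_0}$.

Apply Proposition~\ref{prop-norm} to $x_{n_0}$, with all $z_i=0$. The
numbers $R_2$ and $R_3$ are finite by \eqref{eq-growth}. In $R_1$, an
auxiliary block contributes $0$, and a main block of level $n_0$
contributes at most $2^{n_0}$. A main block of level $k>n_0$ contributes
at most $2^{k+1}f_k^{-2/(3r)}$, by \eqref{eq-block} and
Proposition~\ref{prop-block}. These numbers are bounded, again by
\eqref{eq-growth}. Thus $\lambda_p(x_{n_0})$ is bounded.

Now take $p=2$. We shall show that $x_n$ is close to a finitely supported
function when $n$ is large. Let $i$ be a main block of level $n$, and put
$h_i=\sum_{e\in i\cap E_{n+1}}a_e\mu_e$, so that $h_i$ has $\ell^1$ norm
$2^n$. Let $Q_i$ be the projection of $\ell^2(H_i)$ onto the span of the
characters which are trivial on at least two places. Define $z_i$ by
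\[
\lambda_2(z_i)=-Q_i\lambda_2(h_i),
\]
and put $z_i=0$ for all other blocks. Each of the remaining characters of
$H_i$ is trivial on at most one place, so
\[
\|\lambda_2(z_i+h_i)\|\le2^{n+1}/d_{n+1}.
\]

For each $e\in i$ we have
$Q_i\le\sum_{e'\in i,\,e'\ne e}\lambda_2(\mu_{e'})$. Since distinct places
intersect trivially,
$1_{L_e}\lambda_2(\mu_{e'})1_{L_e}=|L_{e'}|^{-1}1_{L_e}$. Hence
$\|Q_i1_{L_e}\|^2\le2f_n^{12}/|V_n|$, and summing over $e\in i$ gives
\[
\|1_{X(H_i)}Q_i\|=\|Q_i1_{X(H_i)}\|\le(2f_n^{12})^{3/2}|V_n|^{-1/2}.
\]

Apply Proposition~\ref{prop-norm} to $x_n+\sum_iz_i$. We have just shown
that
\begin{align*}
R_1&\le\max\Bigl(2^{n+1}/d_{n+1},\ \sup_{k>n}2^kf_k^{-1/3}\Bigr),\\
R_4&\le2^{n+1}N_n(2f_n^{12})^{3/2}|V_n|^{-1/2}.
\end{align*}
By \eqref{eq-growth}, these bounds tend to $0$ as $n\to\infty$, and so do
$R_2$ and $R_3$. Since $x_{n_0}-x_n-\sum_iz_i$ is finitely supported, it
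follows that $\lambda_2(x_{n_0})\in C_r^*(\Gamma)$.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Part (1) is Proposition~\ref{prop-bounded}. For the other parts, let $u_i$
be the indicator of $X(H_i)\setminus\{1\}$, so that
$u_i=\sum_{e\in i}1_{L_e\setminus\{1\}}$. By Lemma~\ref{lem-intersect},
\[
\sum_{s\in H_i}y(s)=\sum_sy(s)u_i(s)=\sum_{e\in i,\ e\notin E_{n_0}}a_e.
\]
By \eqref{eq-block}, this number is $0$ unless $i$ is one of the $N_{n_0}$
main blocks of level $n_0$, in which case it is $-(-2)^{n_0}$. Therefore
\begin{equation}\label{eq-pair}
\sum_iw_i\sum_{s\in H_i}y(s)=\sum_iw_i\sum_sy(s)u_i(s)=-1.
\end{equation}

For (2), put $u=\sum_iw_i1_{H_i}$. This series converges absolutely in
$A(\Gamma)$ by \eqref{eq-weights}. Pairing term by term, and using
\eqref{eq-finite} and \eqref{eq-pair}, gives
$\langle\lambda_2(y),u\rangle=-1$. On the other hand, if $y(s)\ne0$, then
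$s\in L_e\setminus\{1\}$ for some $e\notin E_{n_0}$. By
Lemma~\ref{lem-intersect} and \eqref{eq-weights}, we then have
$u(s)=\sum_{i\ni e}w_i=0$.

For (3), let $p\ne2$. By Lemma~\ref{lem-places} there are tensors
$t_i\in\ell^p(H_i)\otimes\ell^{p'}(H_i)$ with $\hat t_i=u_i$ and
$\|t_i\|\le C_p$. The series $t'=\sum_iw_it_i$ converges absolutely in
$\ell^p(\Gamma)\ptens\ell^{p'}(\Gamma)$. Each $t_i$ is finite, so
\eqref{eq-finite} and \eqref{eq-pair} give
$\langle\lambda_p(y),t'\rangle=-1$. By \eqref{eq-weights},
\[
\widehat{t'}=\sum_e\Bigl(\sum_{i\ni e}w_i\Bigr)1_{L_e\setminus\{1\}}
=\frac{(-2)^{-n_0}}{N_{n_0}}\sum_{e\in E_{n_0}}1_{L_e\setminus\{1\}}.
\]
This function has finite support, so it is the coefficient function of a
finite tensor $t''$. Since $y$ vanishes on that support, \eqref{eq-finite}
gives $\langle\lambda_p(y),t''\rangle=0$. Thus $t=t'-t''$ has the required
properties.
\end{proof}

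\begin{proof}[Proof of Theorems~\ref{thm-eymard} and~\ref{thm-herz}]
Extend $y$, $u$ and $t$ by zero to $G$. On $\ell^p(G)$, the operator
$\lambda_p(y)$ is a direct sum of copies of the corresponding operator on
$\ell^p(\Gamma)$. So all the assertions of Theorem~\ref{thm-main} remain
true over $G$.

The weak$^*$ continuous functional $u$ annihilates $\lambda_2(s)$ for
every $s\in\supp y$, but does not annihilate $\lambda_2(y)$. This proves
the first assertion of Theorem~\ref{thm-eymard}. If $v$ is finitely
supported, then
$\langle\lambda_2(y),uv\rangle=\sum_sy(s)u(s)v(s)=0$. By density,
$\lambda_2(y)$ annihilates $\overline{uA(G)}$, and so this ideal does not
contain $u$.

For $p\ne2$, the tensor $t$ annihilates $PM_p(G)$, but does not annihilate
the element $\lambda_p(y)$ of $CV_p(G)$. This proves
Theorem~\ref{thm-herz}.
\end{proof}

\begin{rem}
Daws and Spronk \cite{DS} proved that $CV_p(G)$ is the bicommutant of
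$PM_p(G)$. So Theorem~\ref{thm-herz} says that the double commutant
theorem fails for the regular representation of $G$ on $\ell^p(G)$, for
every $p\ne2$.
\end{rem}

\chapter{Applications}
\label{chap-apps}

We return to coactions, and then record a consequence for Banach spaces.
Throughout this chapter, $G$ is a discrete group which contains $\Gamma$,
and $\lambda=\lambda_2$.

\section{Crossed products of invariant subspaces}

The canonical coaction $\delta$ of $G$ on $C_r^*(G)$ sends $\lambda(s)$ to
$\lambda(s)\otimes s$. It is normal and nondegenerate, and the slice map
$\delta_v$ multiplies Fourier coefficients by $v$. Its crossed product is
the algebra of compact operators on $\ell^2(G)$, realized as the closed
span of $C_r^*(G)M(c_0(G))$, where $M$ is the representation by
multiplication operators \cite[Section A.7]{EKQR}.

Call a closed subspace $Y$ of $C_r^*(G)$ \emph{invariant} if
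$\delta_v(Y)\subseteq Y$ for all $v\in A(G)$, and let $Y\times G$ be the
closed span of $YM(c_0(G))$. For an amenable group, Fej\'er's theorem
shows that $Y$ is spanned by the translations it contains, and hence that
$Y\times G$ determines $Y$. This form of duality fails in general.

\begin{cor}
There are invariant subspaces $Y_0\subseteq Y_1$ of $C_r^*(G)$ which have
different weak$^*$ closures in $VN(G)$, but satisfy
$Y_0\times G=Y_1\times G$. The $A(G)$-module $Y_1$ is degenerate, in the
sense that the elements $\delta_v(a)$, for $v\in A(G)$ and $a\in Y_1$, do
not span a dense subspace.
\end{cor}

\begin{proof}
Let $S=\supp y$, let $Y_0$ be the closed span of $\lambda(S)$, and let
$Y_1$ consist of the elements of $C_r^*(G)$ whose Fourier coefficients
vanish off $S$. Both are invariant, and $\lambda(y)$ lies in $Y_1$ but not
in the weak$^*$ closure of $Y_0$. If $a\in Y_1$, then $\delta_v(a)\in Y_0$
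for finitely supported $v$, and hence for all $v\in A(G)$. So $Y_1$ is
degenerate.

If $\lambda(x)\in Y_1$ and $g\in G$, then
\[
\lambda(x)M(1_{\{g\}})=\sum_{s\in S}x(s)\lambda(s)M(1_{\{g\}}).
\]
The series converges in norm, because $x\in\ell^2(G)$. Thus
$Y_1\times G\subseteq Y_0\times G$.
\end{proof}

\begin{cor}
The subset $S=\supp y$ of the discrete group $G$ is not a set of spectral
synthesis for $A(G)$.
\end{cor}

\begin{proof}
The function $u$ vanishes on $S$. It is not a limit of finitely supported
functions which vanish on $S$, since $\lambda(y)$ annihilates all of
these.
\end{proof}

\section{The approximation property}

The failure of the operator space approximation property for
$C_r^*(SL_3(\mathbb Z))$ was proved in \cite{LS}. For our group, the trace
argument of Enflo and Davie \cite{Enf,Dav} gives the failure of the Banach
space property as well. We include this as a by-product, and do not claim
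that it is the first such example.

\begin{prop}
The Banach space $C_r^*(G)$ does not have Grothendieck's approximation
property.
\end{prop}

\begin{proof}
For a bounded operator $T$ on $C_r^*(G)$, let $\phi_T(s)$ be the Fourier
coefficient of $T\lambda(s)$ at $s$. Put
\[
\pi_n=|E_n|^{-1}\sum_{e\in E_n}\mu_e,
\qquad
\beta_n(T)=\sum_s\pi_n(s)\phi_T(s).
\]
Then $\beta_n(\mathrm{id})=1$. If $T$ has finite rank, then
$\phi_T\in\ell^2(G)$; since $\pi_n$ is a probability measure with
$\max_s\pi_n(s)\to0$, we then have $\beta_n(T)\to0$.

The difference $\pi_n-\pi_{n+1}$ is the average of the $\kappa_i$ over the
main blocks $i$ of level $n$. By orthogonality of characters,
\[
\sum_s\kappa_i(s)\phi_T(s)
=\frac1{|H_i|}\sum_{\chi\in\widehat{H_i}}
\bigl\langle T\lambda(\chi\kappa_i),\overline\chi1_{H_i}\bigr\rangle.
\]
Here $\overline\chi1_{H_i}$ has norm $1$ in $A(G)$, and
$\|\lambda(\chi\kappa_i)\|=\|\lambda(\kappa_i)\|\le f_n^{-1/3}$.

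Let $K$ consist of $0$, the translations $\lambda(s)$ for
$s\in\supp\pi_{n_0}$, and all the elements $2^n\lambda(\chi\kappa_i)$ with
$i$ main of level $n\ge n_0$. By \eqref{eq-growth}, $K$ is compact. We
have shown that
$|\beta_n(T)-\beta_{n+1}(T)|\le2^{-n}\sup_{k\in K}\|Tk\|$, and therefore
\[
|\beta_n(T)|\le2\sup_{k\in K}\|Tk\|\qquad\text{for all }n\ge n_0.
\]
Applying this to $\mathrm{id}-T$ and letting $n\to\infty$, we see that
$\sup_{k\in K}\|k-Tk\|\ge1/2$ for every $T$ of finite rank.
\end{proof}

\appendix

\chapter{Graphs of Large Girth}

Here we prove the lemma used to assemble the configuration. The switching
argument is in the tradition of Erd\H os and Sachs \cite{ES}. Multiple
edges are allowed, and two parallel edges count as a cycle of length $2$.

\begin{lem}\label{lem-girth}
Let $\Theta$ be a finite bipartite graph on $E\sqcup I$ whose degrees are
at most $\Delta$, where $\Delta\ge2$. Let $\mathcal L$ be a set of more
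than $4\Delta^{11}$ edges whose removal leaves a graph of girth at least
$12$. Then the endpoints in $E$ of the edges in $\mathcal L$ can be
permuted among these edges so that the resulting graph has girth at least
$12$.
\end{lem}

\begin{proof}
Such permutations do not change the degrees. Choose one for which
$(c_2,c_4,\dots,c_{10})$ is lexicographically least, where $c_k$ is the
number of cycles of length $k$. Suppose that a shortest cycle has length
$k\le10$. It contains an edge $\{e,i\}$ of $\mathcal L$. At most
$4\Delta^{11}$ edges have an endpoint within distance $10$ of $e$ or $i$,
so $\mathcal L$ contains an edge $\{e',i'\}$ both of whose endpoints are
at distance at least $11$ from $e$ and $i$. Replace these two edges by
$\{e,i'\}$ and $\{e',i\}$. This destroys a cycle of length $k$.

Consider a cycle which uses at least one of the new edges. If it uses
exactly one, then the rest of it is an old path from $\{e,i\}$ to
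$\{e',i'\}$, and its length is at least $12$. If it uses both, then the
rest of it consists of two old paths which avoid the replaced edges.
Either these paths run from $\{e,i\}$ to $\{e',i'\}$, and the length is
again at least $12$, or one joins $e$ to $i$ and the other joins $e'$ to
$i'$. In the last case each path formed a cycle with one of the replaced
edges, so each has length at least $k-1$, and the new cycle has length at
least $2k$. Thus no cycle of length at most $k$ has been created, which
contradicts minimality.
\end{proof}

\backmatter

\end{document}
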